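\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\title[The Lorenz equations and the geometric model]{The Lorenz equations and the extended geometric model: topological equivalence and a sharp threshold for periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pinsky showed that for some parameters the Lorenz equations can be deformed to the extended geometric model, a flow on the three sphere that completes the modular geodesic flow. We prove, without computer assistance, that on an open set of parameters the equations themselves are topologically equivalent to this model. We also determine all values of $\sigma$ and $\beta$ for which the model occurs inside the Lorenz flow. If $3\sigma>2\beta+1$, it does so for an interval of Rayleigh numbers, and every Lorenz link is realized by hyperbolic periodic orbits. If $3\sigma\le 2\beta+1$, every solution converges to an equilibrium, whatever the Rayleigh number.
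\end{abstract}

\maketitle

\section{Introduction}

The Lorenz equations \cite{Lor63}
\begin{equation}\label{eq:lorenz}
\dot x=\sigma(y-x),\qquad \dot y=\rho x-y-xz,\qquad \dot z=xy-\beta z
\end{equation}
depend on three positive parameters. For $\rho>1$ they have three equilibria, a saddle $O$ at the origin and the two wing centers $p^\pm$. The flow extends to $S^3=\R^3\cup\{\infty\}$, with a source at infinity.

Much of our picture of these equations comes from the geometric models of \cite{ABS77,GW79}, whose periodic orbits form the Lorenz links of Birman and Williams \cite{BW83}. Smale's 14th problem \cite{Sma98} asks whether the equations really behave like the models. At the classical parameters $\sigma=10$, $\beta=8/3$, $\rho=28$, Tucker \cite{Tuc99} gave a positive answer by a computer assisted proof. Also with a computer, Mrozek, Srzednicki and Wanner \cite{MSW26} recently obtained a semiconjugacy to the full shift at $\rho=18$, and Parker \cite{Par24} proved convergence to equilibria for a range of smaller $\rho$.

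Less is known analytically. Following work of Belykh \cite{Bel84}, Leonov \cite{Leo88} and Hastings and Troy \cite{HT92}, Chen \cite{Che96} showed that $O$ has a homoclinic orbit for some $\rho$ if and only if $3\sigma>2\beta+1$; see \cite{BBS25} for recent results on such orbits. Chen also found hyperbolic sets for large $\rho$ \cite{Che95}. Ovsyannikov and Turaev \cite{OT17} proved that a larger family of equations has a Lorenz attractor, at values that do not correspond to positive parameters in \eqref{eq:lorenz}.

Ghys \cite{Ghy07} discovered that Lorenz knots are the periodic orbits of the modular geodesic flow, which lives on the complement of a trefoil. Bonatti and Pinsky \cite{BP21} then constructed the \emph{extended geometric model} $X_1$. This is a flow on $S^3$ whose recurrent set consists of a source, two sinks, a saddle and a suspended horseshoe. Its four equilibria lie on an invariant trefoil, and it is a completion of the modular flow. Pinsky \cite{Pin23} showed that \eqref{eq:lorenz} has a heteroclinic trefoil for some parameter, and that the flow at this parameter can be deformed to $X_1$ through flows with a cross section. It follows there that all Lorenz knots occur. A deformation does not show that these orbits are hyperbolic or that there are no others, and the question of an actual equivalence is left open in both \cite{BP21} and \cite{Pin23}.

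Our main theorem replaces the deformation by a topological equivalence, that is, a homeomorphism taking oriented orbits to oriented orbits. A \emph{trapping ball} is a smooth closed ball along whose boundary the flow points strictly inwards.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ with the following property. Whenever $3\sigma>2\beta+1$, there are $\rho_*>1$ and $\varepsilon>0$ such that for all $\rho\in(\rho_*,\rho_*+\varepsilon)$:
\begin{enumerate}
\item There are trapping balls $B$ and $B^\pm$, with $p^\pm\in B^\pm\subset\{\pm x>0\}\cap\operatorname{int}B$, such that a homeomorphism of $S^3$ restricts to a topological equivalence between the Lorenz flow on $B\setminus(B^+\cup B^-)$ and the flow $X_1$ outside three balls, which lie in the basins of its source and its two sinks.
\item If in addition $3\sigma<2\beta+1+\kappa\beta$, the Lorenz flow is topologically equivalent to $X_1$ on all of $S^3$. In particular it has a heteroclinic trefoil, and its nonwandering set consists of the equilibria and one hyperbolic horseshoe.
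\end{enumerate}
\end{theorem}

The proof shows that the conclusions hold on open sets of parameters $(\sigma,\beta,\rho)$. Part (1) includes $\sigma=10$, $\beta=8/3$, and part (2) covers an interval of $\sigma$ for every $\beta$. The next theorem shows that the hypothesis $3\sigma>2\beta+1$ cannot be weakened. It extends the classical criterion $2\sigma\le\beta$ for global stability to the whole range in which Chen excluded homoclinic orbits.

\begin{theorem}\label{thm:below}
If $3\sigma\le2\beta+1$, then for every $\rho$ every solution of \eqref{eq:lorenz} converges to an equilibrium.
\end{theorem}

We do not keep track of the orientation of $S^3$, so links are understood up to a common mirror reflection.

\begin{corollary}\label{cor:knots}
For given $\sigma,\beta>0$ the following are equivalent:
\begin{enumerate}
\item $3\sigma>2\beta+1$;
\item the Lorenz equations have a periodic orbit for some $\rho$;
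\item for all $\rho$ in some open interval, every Lorenz link is realized by hyperbolic periodic orbits.
\end{enumerate}
At the parameters of Theorem~\ref{thm:main}(2), all but two of the periodic orbits correspond bijectively to the periodic orbits of the modular geodesic flow, and the correspondence preserves link types.
\end{corollary}

The horseshoe is created by the homoclinic explosion described in \cite{ABS77,KY79}. The main new tool is a comparison principle along the homoclinic orbit (Lemma~\ref{lem:region}), which determines its orientation and controls the two wings for all admissible $\sigma$ and $\beta$. A logarithmic Lyapunov function (Lemma~\ref{lem:lyap}) gives Theorem~\ref{thm:below} and removes the balls in part (2). We expect part (2) to hold without the upper bound on $\sigma$, but we have not proved this; see Remark~\ref{rem:open}.

\section{Convergence below the threshold}

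In this section we introduce the variables used throughout and prove Theorem~\ref{thm:below}. It is well known that all solutions tend to $O$ when $\rho\le1$, so we assume $\rho>1$. The bounded complete orbits form a compact global attractor $\cA$. Put
\[
\lambda=\sigma+1,\quad k=3\sigma-2\beta-1,\quad K=k+\lambda=4\sigma-2\beta,\quad
\Omega=\sqrt{\sigma(\rho-1)+\lambda^2/4},\quad \mu=\Omega-\lambda/2 .
\]
The eigenvalues at $O$ are $\mu$, $-\beta$ and $-\mu-\lambda$. Note that $k+2\beta<3\lambda$. Set
\[
n=x^2/4,\qquad Z=\sigma z,\qquad Q=Z-2n,\qquad u=e^{\lambda t/2}x/2 .
\]
The variable $Q$ goes back to Yudovich and to Shimizu and Morioka (see \cite{BBS25}). The equations become
\begin{equation}\label{eq:u}
\ddot u=(\Omega^2-Z)u,\qquad \dot Q=Kn-\beta Q .
\end{equation}
If $K>0$, then $Q>0$ on $\cA\setminus\{O\}$. On an orbit tending to $O$ we have $u,\dot u=O(e^{-\Omega t})$, since a growing solution $u$ would make $x$ unbounded. Where $x\ne0$, define
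\[
s=-\dot u/u,\qquad D=\Omega^2-s^2,\qquad J=Q+n-D,\qquad h=Z-D=J+n,\qquad r=Q/n .
\]
Then
\begin{equation}\label{eq:s}
\dot s=h,\qquad \dot n=-(2s+\lambda)n,\qquad \dot J=2sJ+kn-\beta Q,\qquad \dot r=K+(2s+\lambda-\beta)r .
\end{equation}
The function $I=nJ$ is a polynomial in $x,y,z$, equal to $\dot x^2/4$ when $x=0$. It extends the known Darboux polynomial of the case $\sigma=1/3$, $\beta=0$, and satisfies
\begin{equation}\label{eq:I}
\dot I=-\lambda I+n(kn-\beta Q).
\end{equation}
When $K>0$ we also use $q=\beta Q/K$, for which $\dot q=\beta(n-q)$.

\begin{lemma}\label{lem:lyap}
Let $a=\beta/\lambda$. Suppose that $n,q,M>0$ and $\dot M=-\lambda M+\lambda n\big((1+b)q-bn\big)$ for a constant $b$. Put
\[
G_b(M,q)=\frac q\lambda\log\frac M{q^2}+(1+2a+b)\frac q\beta,\qquad X=\frac nq,\qquad Y=\frac M{nq}.
\]
Then $\dot G_b+M/n-n=q\Phi$, where
\[
\Phi=\frac{(1-Y)^2}Y+a(X-1)\log(XY)+b\,\frac{(1-X)(1-Y)}Y .
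\]
Moreover $\Phi>0$ unless $X=Y=1$, in each of the following cases:
\begin{enumerate}
\item[(i)] $b=0$ and $a<2$;
\item[(ii)] $a\le3/2$, $0<b\le a/4$ and $b\max(1,X)\le1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity follows by differentiation. We claim that
\begin{equation}\label{eq:XY}
(X-1)\log(XY)\ge-\frac{(1-Y)^2}{2Y}.
\end{equation}
If the left side is negative, then $|\log Y|=c+d$ with $c=|\log X|$ and $d=|\log(XY)|$, and
\[
|X-1|\,d\le2\sinh c\,\sinh d\le\cosh(c+d)-1=(1-Y)^2/(2Y).
\]
This proves \eqref{eq:XY}. In case (i) it gives $\Phi>0$ for $Y\ne1$, while $\Phi=a(X-1)\log X$ for $Y=1$.

In case (ii), suppose first that $b|X-1|\le|1-Y|/5$. Then \eqref{eq:XY} gives $\Phi\ge(1-Y)^2/(20Y)$, and $Y=1$ forces $X=1$. Otherwise
\[
|1-Y|<5b|X-1|\le\tfrac12\min(1,|\log X|).
\]
Hence $Y>1/2$ and $|\log Y|\le\frac32|1-Y|$. So $\log(XY)$ has the sign of $X-1$ and modulus greater than $|1-Y|/2$, and $\Phi>(a/2-2b)|X-1||1-Y|\ge0$.
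\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Limit sets are connected and chain recurrent \cite{Con78}. It is therefore enough to show that $\cA$ consists of the equilibria and of orbits connecting them, without cycles.

The case $K\le0$ is classical. If $K<0$, the function
\[
\tfrac12\dot x^2+\tfrac12\big(Q-\sigma(\rho-1)\big)x^2+\tfrac18x^4-\beta Q^2/K
\]
has derivative $-\lambda\dot x^2+2\dot Q^2/K$, so it decreases strictly along nonconstant orbits in $\cA$. If $K=0$, then $Q=0$ on $\cA$ and we omit the last term.

Since $k\le 0$, the remaining case is $\theta=K/\lambda\in(0,1]$, and then $a<2$. On $\cA\setminus\{O\}$ define the positive continuous functions
\[
M_1(t)=\lambda\int_0^\infty e^{-\lambda\tau}(nq)(t-\tau)\,d\tau,\qquad
M_2(t)=\lambda\int_0^\infty e^{-\lambda\tau}n(t-\tau)^2\,d\tau .
\]
By \eqref{eq:I}, $-I=\theta M_1+(1-\theta)M_2>0$. In particular $x\neq0$ on $\cA\setminus\{O\}$. Also $\Omega^2u^2\ge-e^{\lambda t}I$, and the right side is positive and increasing. Thus no orbit in $\cA\setminus\{O\}$ tends to $O$ in forward time. Let
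\[
V=-s+\theta\,G_0(M_1,q)+\frac{2(1-\theta)}\lambda\sqrt{M_2}.
\]
Since $-\dot s=-I/n-n$, Lemma~\ref{lem:lyap} with $M=M_1$ and $b=0$ gives
\[
\dot V=\theta q\Phi+(1-\theta)(M_2-n^2)\Big(\frac1n-\frac1{\sqrt{M_2}}\Big)\ge0 .
\]
If $V$ is constant on an orbit, then $n\equiv q$, so the orbit is an equilibrium. Hence the points other than $O$ of any limit set of an orbit in $\cA$ are equilibria, and each such limit set is a single equilibrium. No connecting orbit ends at $O$, and $V$ excludes cycles between the wing centers.
\end{proof}

\section{The existence of an orientable homoclinic butterfly}

From now on $k>0$, so that $K>\lambda$ and $\beta<3\lambda/2$. In this section we find a homoclinic orbit along which $s$ is monotone, and we determine the return map near it. The first step is a shooting argument, as in \cite{HT92,Che96}. We include it because we need the monotonicity.

\begin{proposition}\label{pro:hom}
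There is $\rho_*>1$ at which the positive separatrix of $O$ is a homoclinic orbit $\Gamma^+\subset\{x>0\}$. Along it $s$ increases from $-\Omega$ to $\Omega$, and $J>0$, $\dot r>0$. At $\rho_*$ we have
\begin{equation}\label{eq:bounds}
2\mu k>\beta\lambda,\qquad \Omega<\max(4K,\,16\beta K/k),
\end{equation}
and along $\Gamma^+$
\begin{equation}\label{eq:rbound}
r\le K/(\Omega-s-K)\quad\text{when } s<\Omega-K .
\end{equation}
For every $\rho>\rho_*$, the variable $s$ increases along the separatrix until $x$ vanishes.
\end{proposition}

\begin{proof}
As $t\to-\infty$ along the separatrix, $n$, $Q$, $s+\Omega$ and $h$ are asymptotic to positive multiples of $e^{2\mu t}$, locally uniformly in $\rho$, and $r\to r_0=K/(\beta+2\mu)$. Let $(-\infty,T)$ be the maximal interval on which $h>0$ and $s<\Omega$. There
\[
r(t)=K\int_0^\infty e^{-\beta\tau}\frac{n(t-\tau)}{n(t)}\,d\tau,\qquad
e^{\lambda t}I(t)=\int_{-\infty}^te^{\lambda\tau}n^2(k-\beta r)\,d\tau .
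\]
Since $s$ increases, the first formula gives $\dot r>0$. By the second, once $J\le0$, the function $e^{\lambda t}I$ decreases strictly until time $T$.

Let $\mathcal I$ be the set of $\rho$ for which $J<0$ at some time before $T$. Let $\mathcal O$ be the set for which $T<\infty$ and $s(T)=\Omega$. In the second case $h(T)>0$ and $J(T)=Q+n>0$. So the two sets are open and disjoint. For $\rho\in\mathcal O$, the inequality $\dot s>s^2-\Omega^2$ shows that $s$ goes on to blow up, that is, $x$ vanishes.

If $\rho$ is in neither set, then $J>0$ and $h>n$ before $T$. Hence $T=\infty$ and $\int n\,dt\le2\Omega$. It follows that $n\to0$ and $Q\to0$, and then $\dot s=Z-D$ forces $s\to\Omega$. So the separatrix is homoclinic.

If $2\mu k\le\beta\lambda$, then $\beta r_0\ge k$ and $\rho\in\mathcal I$. This applies to $\rho$ near $1$.

As long as $J>0$ and $s<\Omega$, we have $dQ/ds\le K$. Therefore $Q\le K(s+\Omega)$ and $n=D+J-Q\ge(s+\Omega)(\Omega-s-K)$, which gives \eqref{eq:rbound}. Suppose now that $\Omega\ge4K$ and $k\Omega\ge16\beta K$. Then $\beta r_0<k$, so $J>0$ initially. By \eqref{eq:rbound}, $\beta r\le k/4$ and $J>0$ until $s$ reaches $\Omega/2$. For $\Omega/4\le s\le\Omega/2$ we have $\dot J\ge\frac12\Omega J+\frac34kn\ge\frac34kh$. So $J\ge3k\Omega/16\ge3\beta K$ when $s=\Omega/2$. From then on $\dot J\ge\Omega J-2\beta K\Omega>0$ until $s=\Omega$, and thus $\rho\in\mathcal O$.

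The number $\rho_*=\inf\{\rho:(\rho,\infty)\subset\mathcal O\}$ lies in neither set, and it has all the stated properties.
\end{proof}

For the rest of this section $\rho=\rho_*$. Let $\Gamma^-$ be the image of $\Gamma^+$ under the symmetry $(x,y,z)\mapsto(-x,-y,z)$. We call $\Gamma^+\cup\Gamma^-\cup\{O\}$ the \emph{butterfly}.

We next show that its saddle value is positive. Under additional conditions on the parameters, $\mu<\beta$ is known to imply convergence to equilibria \cite{LKKK16}. Our proof starts from a standard bound on the second moment of $z$ (see \cite{Gol18}).

\begin{proposition}\label{pro:saddle}
At $\rho_*$ we have $\beta<\mu$.
\end{proposition}

\begin{proof}
Integrating the derivatives of $x^2$, $z$ and $y^2+z^2$ along $\Gamma^+$ gives
\[
\int x^2=\int xy=\beta\int z,\qquad \int y^2+\beta\int z^2=\rho\int xy .
\]
Since $y^2\ge2xy-x^2$, it follows that $\int Z\big(\sigma(\rho-1)-Z\big)\,dt\ge0$. Note also that $s>\lambda/2$ implies $\dot x<-\sigma x$, hence $y<0$ and $\dot Z<-\beta Z$.

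Suppose $\mu\le\beta$, and rescale time so that $\lambda=1$. Then $\mu<3/2$ and $\Omega=\mu+\frac12$. Put $E=s^2-\frac14$ and $\vartheta=h/D>0$. The last integrand equals $(h+D)(E-h)$, and $dt=ds/h$, so
\begin{equation}\label{eq:moment}
\int_{-\Omega}^{\Omega}\Big(\frac E\vartheta-\vartheta D\Big)ds\ \ge\ \int_{-\Omega}^\Omega(D-E)\,ds=\tfrac23\mu^3+\mu^2+\mu+\tfrac13 .
\end{equation}
We bound the left side on three intervals, using $\dot\vartheta=(1+\vartheta)(\dot Z/Z+2s\vartheta)$. On the two outer intervals we write $p=|s|-\frac12\in(0,\mu)$, so that $E=p(p+1)$ and $D=(\mu-p)(\mu+p+1)$.

For $s<-\frac12$ we have $\dot Z/Z>\dot n/n=2p$, because $Z=n(2+r)$ and $\dot r>0$. The difference $\vartheta-2p/(2p+1)$ tends to $0$ as $t\to-\infty$ and increases whenever it is negative. So it is never negative. As $D\ge(\mu-p)(2p+1)$, this interval contributes at most
\[
\int_0^\mu\big((p+1)(p+\tfrac12)-2p(\mu-p)\big)\,dp=\tfrac34\mu^2+\tfrac12\mu .
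\]
For $s>\frac12$ we have $\dot\vartheta\le(1+\vartheta)(2\Omega\vartheta-\mu)$. Hence $\vartheta\ge\mu/(2\mu+1)$, since otherwise $\vartheta$ would reach zero in finite time. This interval contributes at most
\[
\frac{2\mu+1}\mu\Big(\frac{\mu^3}3+\frac{\mu^2}2\Big)-\frac\mu{2\mu+1}\Big(\frac{2\mu^3}3+\frac{\mu^2}2\Big)\le\tfrac13\mu^3+\tfrac43\mu^2+\tfrac12\mu .
\]
For $|s|<\frac12$ the integrand is at most $-2\sqrt{|E|D}\le-2\mu\sqrt{1/4-s^2}$, which contributes at most $-\frac34\mu$.

Inserting these bounds in \eqref{eq:moment} gives $4\mu^3-13\mu^2+9\mu+4\le0$. But this polynomial equals $\mu(2\mu-3)^2+4-\mu^2$, which is positive for $0<\mu<2$.
\end{proof}

\subsection{Two invariant regions}

Along $\Gamma^+$ we regard $J,r,n,h$ as functions $J_*,r_*,n_*,h_*$ of $s\in(-\Omega,\Omega)$. At any point with $x\ne0$ and $|s|<\Omega$ put
\[
v=J_*(s)-J,\qquad w=Q-r_*(s)\,n .
\]
Subtracting the relation $n+Q=D+J$ from the same relation on $\Gamma^+$, we get
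\begin{equation}\label{eq:triangle}
n_*-n=\frac{v+w}{1+r_*},\qquad h_*-h=v+\frac{v+w}{1+r_*}.
\end{equation}
Thus $(s,v,w)$ are coordinates in which $\Gamma^+=\{v=w=0\}$. Define the open sets
\[
\cD^\pm=\{\pm x>0,\ |s|<\Omega,\ v>0,\ w>0\}.
\]
Each is fibered by open triangles over $(-\Omega,\Omega)$, so it is contractible. Each is bounded, since $n+Q\le D+J_*$ on it.

\begin{lemma}\label{lem:region}
Let $F=\beta D+(k+2\beta-2s)J$, let $F_*(s)$ be its value on $\Gamma^+$, and let $g=F_*/h_*$. Then $g=k+\beta-J_*'>0$, and
\begin{equation}\label{eq:coop}
\dot v=(2s-k-2\beta)v+g\,(h_*-h),\qquad \dot w=-\beta w+n\,r_*'\,(h_*-h).
\end{equation}
The regions $\cD^\pm$ are forward invariant.
\end{lemma}

\begin{proof}
Substituting $Q=D+J-n$ in \eqref{eq:s} gives $\dot J=(k+\beta)h-F$. This yields the formula for $g$, and also $\dot v=F-gh=(F-F_*)+g(h_*-h)$, which is the first equation. The second follows from $w=n(r-r_*)$ and the equations for $n$ and $r$.

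On $\Gamma^+$ we have $J>0$, so $F>0$ as long as $2s\le k+2\beta$. Afterwards
\[
\dot F=-2\beta sh-2hJ+(k+2\beta-2s)\big((k+\beta)h-F\big)<(2s-k-2\beta)F .
\]
If $F$ reached zero, it would be negative and decreasing from then on, contradicting $F\to0$. Hence $g>0$.

By \eqref{eq:triangle}, the system \eqref{eq:coop} is linear in $(v,w)$ with positive off-diagonal coefficients. So it preserves positivity as long as $|s|<\Omega$. Finally $s$ cannot reach $\pm\Omega$ in finite time, because $n\le n_*(s)$, $n_*(\pm\Omega)=0$ and $\dot n/n$ is bounded.
\end{proof}

\subsection{The return map}

Let $\nu=\beta/\mu<1$. We use the standard description of the passage near a saddle \cite[Theorem~2.17 and \S13.8]{SSTC}. In a small box around $O$ there are $C^2$ coordinates $(\xi,\eta,\zeta)\in[-1,1]^3$, which respect the symmetry and depend continuously on the parameters, with the following properties. The axes are tangent to the eigendirections of $\mu$, $-\mu-\lambda$ and $-\beta$. The local stable manifold is $\{\xi=0\}$. The local unstable manifold is the $\xi$ axis, and the plane field spanned by $\partial_\xi,\partial_\zeta$ along it is invariant. The passage from
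\[
\Sigma=\{\zeta=1,\ |\xi|\le\xi_1,\ |\eta|\le1\}
\]
to $\{\xi=\pm1\}$ is given by $(\eta,\zeta)=(0,|\xi|^\nu)+o(|\xi|^\nu)$. The derivatives of the remainder in $\xi$ and $\eta$ are $o(|\xi|^{\nu-1})$ and $o(|\xi|^\nu)$, uniformly.

We orient the axes so that $\Gamma^+$ leaves through $\xi=1$ and $\zeta$ increases with $z$. Since $Q\ge ce^{-\beta t}$ for large $t$, with $c>0$, the orbits $\Gamma^\pm$ return tangent to the positive $z$ axis. For a small box they meet $\Sigma$ once, at $(0,\pm\eta_0)$ with $|\eta_0|<1$. Here $\eta_0\neq0$ because the two orbits are distinct. For nearby parameters the return map to $\{\zeta=1\}$ is therefore
\begin{equation}\label{eq:return}
P(\xi,\eta)=\pm\big(-m+a_1|\xi|^\nu,\ \eta_0+a_2|\xi|^\nu\big)+o(|\xi|^\nu),\qquad \pm\xi>0,
\end{equation}
with the same derivative bounds. The coefficients are continuous in the parameters, and $m=0$ at $\rho_*$.

\begin{proposition}\label{pro:orient}
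At $\rho_*$ we have $a_1>0$, and $W^s(O)$ is disjoint from $\cD^\pm$. If $\xi_1$ is small, every point of $\Sigma$ with $\pm\xi>0$ is in $\cD^\pm$ when it leaves the box. For $\rho$ slightly larger than $\rho_*$ we have $m>0$.
\end{proposition}

\begin{proof}
In the coordinates $(s,n,Q)$, the orbit $\Gamma^+$ leaves the equilibrium $(-\Omega,0,0)$, whose eigenvalues are $-2\Omega$, $2\mu$ and $-\beta$. So the variational equation along $\Gamma^+$ has a solution with
\[
(\delta s,\delta n,\delta Q)=e^{-\beta t}\big(\tfrac1{2\Omega-\beta},0,1\big)+o(e^{-\beta t}),\qquad t\to-\infty .
\]
For it, $e^{\beta t}\delta J\to-\beta/(2\Omega-\beta)$. In the same limit $nr_*'=n\dot r/h\to0$, and $J_*'=\dot J/h$ has a limit, which is nonnegative because $J_*>0=J_*(-\Omega)$. Hence $\delta v>0$ and $\delta w>0$ near $t=-\infty$. The pair $(\delta v,\delta w)$ solves the linear system \eqref{eq:coop} with coefficients evaluated on $\Gamma^+$, so both components stay positive for all time.

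Since $(\delta n/n)^{\textstyle\cdot}=-2\delta s$, in the original coordinates this solution is asymptotic to a positive multiple of $e^{-\beta t}\partial_z$. Solutions outside the plane field spanned by $\partial_\xi,\partial_\zeta$ grow backwards at the faster rate $\mu+\lambda$. So our solution lies in that plane field and has a positive $\zeta$ component. Therefore $\partial_\zeta v>0$ and $\partial_\zeta w>0$ where $\Gamma^+$ leaves the box. The formula for the passage now shows that points of $\Sigma$ with small $\xi>0$ leave the box inside $\cD^+$.

Points of the box with small $\xi<0$ leave along $\Gamma^-$, so they are not in $\cD^+$. As $\cD^+$ is open and forward invariant, it cannot meet $W^s(O)$. It also follows that $d\xi\ge0$ on the quadrant $\{dv>0,\ dw>0\}$ in the tangent plane to $\Sigma$ at $(0,\eta_0)$. Since the quadrant is open, $d\xi>0$ on it. The image of $\partial_\zeta$ lies in this quadrant, so $a_1>0$.

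Let $\rho$ be slightly larger than $\rho_*$, and suppose $m\le0$. After reaching $\Sigma$, where $0<s<\Omega$, the separatrix either tends to $O$ or leaves through $\xi=1$, where $x>0$ and $s<0$. By Proposition~\ref{pro:hom}, $x$ must vanish in between. But $Z<\Omega^2$ in the box, so after this zero $u$ is negative and decreasing while the orbit stays there. This excludes both possibilities.
\end{proof}

\section{The dynamics past the homoclinic parameter}

In this section we prove Theorem~\ref{thm:main}(1). We first construct the three balls, and then give a criterion for a flow to be equivalent to $X_1$.

\begin{lemma}\label{lem:ball}
Let $A$ be a compact asymptotically stable invariant set of a smooth flow in $\R^3$, and suppose $A$ can be contracted to a point within its basin. Then the basin contains trapping balls that are arbitrarily small neighborhoods of $A$, and trapping balls that contain any given compact subset of the basin.
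\end{lemma}

\begin{proof}
The contraction extends to a neighborhood of $A$, and every compact subset of the basin flows into this neighborhood. So the basin is contractible. There is a smooth proper Lyapunov function on the basin \cite{Wil69}, and its positive sublevel sets are deformation retracts of the basin. They are compact contractible $3$-manifolds, hence bounded by spheres, and they are balls by Alexander's theorem.
\end{proof}

Let $\cK^\pm$ be the maximal invariant subset of the closure of $\cD^\pm$ at $\rho_*$, and put $\cK=\cK^+\cup\cK^-$.

\begin{proposition}\label{pro:balls}
At $\rho_*$ there are compact asymptotically stable invariant sets $A^\pm\subset\cD^\pm$ attracting all of $\cD^\pm$, and $\cK$ is asymptotically stable. There are trapping balls $B^\pm$ and $B$ such that $p^\pm\in A^\pm\subset B^\pm\subset\cD^\pm$, the ball $B$ lies in the basin of $\cK$, and $\cK\cup B^\pm\cup\Sigma\subset\operatorname{int}B$. The maximal invariant subset of $B\setminus\operatorname{int}(B^+\cup B^-)$ is the butterfly.
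\end{proposition}

\begin{proof}
The boundary of $\cD^+$ consists of a segment of the $z$ axis, the orbit $\Gamma^+$, and points at which exactly one of $v,w$ vanishes. By \eqref{eq:coop} the latter points enter $\cD^+$ transversally. So $\cK^+\subset\cD^+\cup\Gamma^+\cup\{O\}$.

No forward orbit in $\cD^+$ stays close to the loop $\Gamma^+\cup\{O\}$. Indeed it cannot tend to $O$, and by \eqref{eq:return} each return at least doubles its positive coordinate $\xi$. Hence the loop is a repeller in $\cK^+$ \cite[\S II.5]{Con78}. Its dual attractor $A^+$ lies in $\cD^+$, is asymptotically stable, and attracts $\cD^+$. Since $\cD^+$ is contractible, Lemma~\ref{lem:ball} gives $B^+$. A trapping ball contains an equilibrium, which here must be $p^+$. The same holds on the other side by symmetry.

By Proposition~\ref{pro:orient}, an orbit starting near the butterfly stays near it until it enters $\cD^+\cup\cD^-$, or else tends to $O$. The set $\cK$ is the global attractor of the semiflow on the closure of $\cD^+\cup\cD^-$. It follows that $\cK$ is asymptotically stable in $\R^3$. This closure is contractible: shrinking $(x,y)$ at fixed $Q$ preserves $s$ and increases $v$ and $w$, and so retracts it to a segment of the $z$ axis. Lemma~\ref{lem:ball} now gives $B$. A complete orbit in $B$ lies in $\cK$, so it either belongs to the butterfly or enters $B^\pm$.
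\end{proof}

Call a flow on $S^3$, smooth on $\R^3$, a \emph{model flow} if it has the following properties.
\begin{enumerate}
\item[(M1)] Its equilibria are a source at $\infty$, two sinks, and a hyperbolic saddle $O$ with two unstable separatrices, which tend to different sinks.
\item[(M2)] There is a transverse rectangle $R$, disjoint from the separatrices, whose first return map $P$ is a \emph{fake horseshoe}. That is, $P$ is defined on two disjoint vertical strips $R_\pm$ that miss the vertical sides, and maps them onto two disjoint horizontal strips that miss the horizontal sides. It satisfies the usual cone conditions, expanding horizontally and contracting vertically, and it preserves the orientation of both directions.
\item[(M3)] The points of $R\setminus(R_-\cup R_+)$ tend to the sinks, except for a vertical arc $L_0\subset W^s(O)$ that crosses the gap between $R_-$ and $R_+$.
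\item[(M4)] Every $\alpha$- or $\omega$-limit set is an equilibrium or lies in the suspension $\Lambda$ of the horseshoe.
\end{enumerate}
The flow $X_1$ has these properties by its construction in \cite[Theorem~2.1]{BP21}, once the rectangle used there is widened slightly beyond the stable leaves of the two corner orbits. The next proposition is a variant of the uniqueness theorem of B\'eguin and Bonatti \cite{BB02}, which is applied in a similar way in \cite{BP21}. We give a proof, following their method, in order to include the saddle.

\begin{proposition}\label{pro:unique}
Any two model flows are topologically equivalent.
\end{proposition}

\begin{proof}
We mark the objects of the second flow by primes. The saddle, its separatrices and the sinks form an asymptotically stable arc. Let $B_0$ be a trapping ball around it given by Lemma~\ref{lem:ball}, disjoint from $R$, and let $S=\partial B_0$. The circle $\gamma=S\cap W^s(O)$ divides $S$ into two disks, one in the basin of each sink. The set $L=S\cap W^u(\Lambda)$ is compact, since its complement consists of the points that come from the source.

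\emph{Step 1: the rectangles.} Foliate the three gaps of $R\setminus(R_-\cup R_+)$ by vertical curves, including $L_0$ and the boundaries of the gaps. Pull these back by the iterates of $P$ and add the stable leaves of the horseshoe. Construct an invariant horizontal foliation in the same way. In the resulting product coordinates, each branch of $P$ is a product of two increasing interval maps. After reversing the vertical direction if necessary, the images of the strips are in the same order for $P$ and $P'$. The interval maps are then conjugate, by homeomorphisms that can be prescribed on the gaps. This gives a homeomorphism $f:R\to R'$ conjugating $P$ to $P'$, with $f(L_0)=L_0'$.

\emph{Step 2: the spheres.} Let $U\supset L$ be the open set of points of $S$ whose orbits meet the interior of $R$. Then $f$ induces a homeomorphism $f_0:U\to U'$. It takes $L$ to $L'$, and by (M3) it takes the open arc $\gamma\cap U$ to $\gamma'\cap U'$. Choose a compact arc $c\subset\gamma\cap U$ containing $\gamma\cap L$.

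We claim that $L\cup c$ is connected. The orbit of a point of $L$ meets $R$ for the last time on an unstable leaf, in one of the three gaps. If this is the middle gap, the leaf joins that point to $L_0$ without meeting $W^s(\Lambda)$. If it is an outer gap and the past itinerary is not constant, the same is true of some preimage. In both cases the original point is joined to $c$ within $L$. Such points are dense in $L$, which proves the claim.

Choose a compact connected surface $N\subset U$ that is a neighborhood of $L\cup c$ and meets $\gamma$ in a single arc. The components of $S\setminus N$ and of $S'\setminus f_0(N)$ are disks, bounded by corresponding circles. The rest of $\gamma$ is an arc across one of these disks, and the rest of $\gamma'$ crosses the corresponding disk. By the Schoenflies theorem, $f_0|_N$ extends to a homeomorphism $H:S\to S'$ with $H(\gamma)=\gamma'$.

\emph{Step 3: outside the balls.} Change time so that all return times to $R$ and $R'$ equal $1$, and call the flows $\phi_t,\phi_t'$. Then $f$ extends to a conjugacy $\hat f$ between the open sets of orbits that meet the interiors of the rectangles. For $p\in N$ we have $\hat f(p)=\phi'_{\tau(p)}H(p)$ with $\tau$ continuous. Extend $\tau$ continuously to $S$. Map $\phi_t(p)$ to $\phi'_{t+\tau(p)}H(p)$ for all $p\in S$, and use $\hat f$ on $W^s(\Lambda)$.

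An orbit starting close to a point of $W^s(\Lambda)$ either lies in $W^s(\Lambda)$ or meets $S$ close to $L$, hence in $N$. So our map agrees with $\hat f$ near $W^s(\Lambda)$. The same applies to its inverse, and the map is a homeomorphism. After sliding the image of $S$ onto $S'$ along the orbits and adding the source, we obtain an equivalence $S^3\setminus\operatorname{int}B_0\to S^3\setminus\operatorname{int}B_0'$ extending $H$.

\emph{Step 4: inside the balls.} Choose continuous functions on $B_0$ and $B_0'$, strictly decreasing along nonconstant orbits, equal to $2$ on the boundary, $1$ at the saddle and $0$ at the sinks. Match the orbits through $S$ and $S'$ by $H$. Match the separatrices and sinks according to the disks of $S\setminus\gamma$. On each orbit use the map that preserves the value of the function. A sequence off the separatrices converges to a point of a separatrix exactly when its entry points approach $\gamma$ from the appropriate side and its values converge to the value at that point. Together with the analogous description at the equilibria, this shows that the map is a homeomorphism.
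\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $\rho$ be slightly larger than $\rho_*$, so that $m>0$ is small. The balls of Proposition~\ref{pro:balls} are still trapping. By upper semicontinuity, the maximal invariant subset of $B\setminus\operatorname{int}(B^+\cup B^-)$ lies in an arbitrarily small neighborhood of the butterfly. Let
\[
R=\Sigma\cap\{|\xi|\le m/2\},\qquad L_0=\Sigma\cap\{\xi=0\}.
\]

Fix $\xi_2\in(0,\xi_1)$, independent of $\rho$, so small that $P$ maps $\{0<|\xi|\le\xi_2\}$ into $\Sigma$, and that on this set the first coordinate $\xi'$ of $P$ satisfies $\xi'\operatorname{sign}\xi\ge4|\xi|-m$. This is possible since $a_1>0$ and $\nu<1$. For $m/2<|\xi|\le\xi_2$, each return keeps the sign of $\xi$ and at least doubles its size. So every point of $\Sigma\setminus R$ reaches one of the compact sets $\Sigma\cap\{\pm\xi\ge\xi_2\}$. At $\rho_*$ these sets flow into $\operatorname{int}B^\pm$ in bounded time without meeting $L_0$, and $B^\pm\cap L_0=\emptyset$. Hence, for $\rho$ close to $\rho_*$, every point of $\Sigma\setminus R$ enters $B^+$ or $B^-$ without meeting $R$. In particular the separatrices, which land at $\xi=\mp m$, enter $B^\mp$.

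By \eqref{eq:return}, the points of $R$ that return to $R$ form two vertical strips, one on each side of $L_0$, on which $|\xi|$ is comparable to $m^{1/\nu}\ll m$. Their images cross $R$ near $\eta=\pm\eta_0$. On these strips $\partial_\xi P=\nu|\xi|^{\nu-1}\big((a_1,a_2)+o(1)\big)$ and $\partial_\eta P=o(1)$ as $m\to0$, which gives the cone conditions. The horizontal orientation is preserved because $a_1>0$. So is the vertical one, since a return map preserves the orientation of the section. Thus the return map is a fake horseshoe.

Finally, a forward or backward half orbit that stays near the butterfly either tends to $O$ or crosses $\Sigma$ infinitely often. In the second case all but finitely many crossings lie in $R$, so its limit set lies in the suspended horseshoe.

Now replace the flow in the balls $B^\pm$ and $S^3\setminus\operatorname{int}B$ by radial flows, with a sink in each of the first two and a source in the third. The result is a model flow, and by Proposition~\ref{pro:unique} it is equivalent to $X_1$.
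\end{proof}

\section{The global dynamics near the threshold}

In this section we prove Theorem~\ref{thm:main}(2) and Corollary~\ref{cor:knots}. Let $\rho=\rho_*$ and $0<k<\kappa\beta$. The letters $c,C$ denote positive absolute constants, and $\kappa$ is chosen small in terms of them.

We rescale time so that $\Omega=1$. This divides $s,\lambda,\beta,k,K$ by $\Omega$ and $n,Q,Z,J$ by $\Omega^2$, and it preserves \eqref{eq:u}--\eqref{eq:I} and \eqref{eq:coop}. By \eqref{eq:bounds},
\begin{equation}\label{eq:small}
\lambda<2\kappa,\qquad \beta<\tfrac32\lambda,\qquad \lambda<K<2\lambda,\qquad k/\beta<\min(\kappa,32\lambda).
\end{equation}
By \eqref{eq:rbound} and Lemma~\ref{lem:region},
\begin{equation}\label{eq:star}
r_*(s)\le4K\ \text{ for } s\le\tfrac12,\qquad J_*(s)\le(k+\beta)(1+s).
\end{equation}
In particular $Q\le2$ and $v\le2$ on $\cD^\pm$.

Put $b=k/\lambda\le1/10$. We have $n\le2$ on $\cA$. Indeed $I\ge n^2-n$ there. At a maximum of $I$ on $\cA$, equation \eqref{eq:I} gives $I\le bn^2$, so $n\le10/9$ and $I\le1/8$ at that point. Hence $n^2-n\le1/8$ on all of $\cA$.

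In order to apply Lemma~\ref{lem:lyap} we need a lower bound on $Q$. The variable $Q$ can become small only if the orbit spends a long time near the $z$ axis, and the regions $\cD^\pm$ allow us to bound this time.

\begin{lemma}\label{lem:Q}
Let $\cM$ be a nonempty compact invariant set with $O\notin\cM$, which is either contained in $\cD^+$ or disjoint from $\cD^+\cup\cD^-$. Then $Q\ge40k/\beta$ on $\cM$.
\end{lemma}

\begin{proof}
Let $Q_0=\min_\cM Q>0$. We may assume $Q_0<1/8$. Put $\ell=\log\frac1{\beta Q_0}$.

\emph{Step 1: passages.} Consider an orbit in $\cM$ and an interval $[t_0,t_1]$ on which $n\le1/4$, with $Q(t_0)\le1/8$. As long as $Q\le1/4$ we have $Z\le3/4$, so $u^2=e^{\lambda t}n$ satisfies $(u^2)^{\textstyle\cdot\cdot}\ge u^2/4$. The maximum principle gives
\begin{equation}\label{eq:convex}
n(t)\le\tfrac14\big(e^{-(t-t_0)/4}+e^{-(t_1-t)/4}\big).
\end{equation}
Applied to initial subintervals, this gives $Q\le1/8+2K<1/4$, so the estimate holds on the whole interval. No such interval is infinite, since $\cM$ would then meet the $z$ axis and contain $O$. Call the interval a \emph{passage} if $n(t_1)=1/4$, and write $T=t_1-t_0$. In the next two steps we show that, for an absolute constant $C_1$,
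\begin{equation}\label{eq:passage}
T\le C_1\ell\ \text{ if } n(t_0)=\tfrac14,\qquad T\le C_1(\ell+\lambda/\beta)\ \text{ if } Q(t_0)=\tfrac18 .
\end{equation}

\emph{Step 2: the case $\cM\cap\cD^\pm=\emptyset$.} We show that $T\le C\ell$ for every passage. Suppose that $T/\ell$ is large, and let $t'=t_1-T/4$. On the passage $\ddot u=(1-Z)u$ with $\frac14\le1-Z\le1$. If $u\dot u\le0$ at $t'$, then
\[
u(t_0)^2\ge ce^{3T/4}(u^2+\dot u^2)(t')\ge ce^{T/4}u(t_1)^2,
\]
which contradicts $u(t_0)^2\le u(t_1)^2$. So $s<0$ on $[t',t_1]$. The equation $\dot s=s^2-(1-Z)$ then gives $-2\le s\le-\frac14$ from time $t'+2$ on.

On $[t'+2,\,t_1-T/8]$, the bound \eqref{eq:convex} gives $n\le e^{-T/32}\le Q_0/2$. Thus $J\le5$ and $\dot J\le2sJ-\beta Q_0/2$ there, and $J$ becomes negative within time $C\ell$. At that moment $|s|<1$, $v>0$ and $r\ge2>r_*(s)$. So the orbit is in $\cD^+\cup\cD^-$, a contradiction.

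\emph{Step 3: the case $\cM\subset\cD^+$.} Let $v_0=\min_\cM v$. At a point where it is attained, \eqref{eq:coop} gives $2s<k+2\beta$. There $F_*\ge\beta D$, and $h_*\le D+2J_*\le2D$ by \eqref{eq:star}, so $g\ge\beta/2$. The equation $\dot v=0$ therefore gives $v_0\ge c\beta w$ at this point.

To bound $w$, follow the orbit backwards to the set $\{s\le\frac12,\ r\ge8K\}$, on which $w\ge Q/2$. Outside this set
\[
\frac d{dt}(\log v+24\log Q)\ge2s-k-26\beta+\frac{24K}r\ge\frac12 .
\]
So the set is reached within time $C(\ell+|\log v_0|)$. Since $\dot w\ge-\beta w$, we obtain
\[
v_0\ge c\beta Q_0\exp\big(-C\beta(\ell+|\log v_0|)\big).
\]
As $\beta$ is small, $v_0\ge e^{-C\ell}$.

By \eqref{eq:s} and \eqref{eq:coop}, the derivative of $\log(nv)$ is at least $-(\lambda+k+2\beta)>-4\lambda$. Hence
\begin{equation}\label{eq:decay}
n(t+\tau)\ge e^{-C\ell-4\lambda\tau}\,n(t)\qquad\text{for }\tau\ge0 .
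\end{equation}
At the midpoint of a passage $n\le e^{-T/8}$, by \eqref{eq:convex}. If $n(t_0)=1/4$, comparison with \eqref{eq:decay} gives $T\le C\ell$. If $Q(t_0)=1/8$, then
\[
\tfrac18\le2e^{-4}+\frac K\beta\max_{[t_0-4/\beta,\,t_0]}n ,
\]
so $n\ge\beta$ at some time in $[t_0-4/\beta,t_0]$. Applying \eqref{eq:decay} from that time gives $T\le C(\ell+\lambda/\beta)$. This completes the proof of \eqref{eq:passage}.

\emph{Step 4: the lower bound.} Choose an orbit with $Q(0)=Q_0$. Let $(-T_1,0]$ be the maximal interval ending at $0$ on which $Q<1/8$, and put $T_0=C_1\ell+3$. If $T_1\le C_1(\ell+\lambda/\beta)+T_0$, then $Q_0\ge\frac18e^{-\beta T_1}\ge ce^{-C\beta\ell}$.

Otherwise \eqref{eq:passage} shows that $n\ge1/4$ at some time in $[1-T_0,-1]$. The coefficient of the linear equation for $u$ is bounded on $[-T_0,0]$, so $\int_{-T_0}^0n\,dt\ge c$. Thus $Q_0\ge e^{-\beta T_0}(Q_0+c\lambda)$. In both cases
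\[
Q_0\ge c\,e^{-C\beta\ell}\min\Big(1,\frac\lambda{\beta\ell}\Big).
\]
Taking logarithms gives $\ell\le\log(1/\beta)+C+C\beta\ell+\log\ell$, so $\ell\le C\log(1/\beta)$. Consequently
\[
Q_0\ge c\min\Big(1,\frac\lambda{\beta\log(1/\beta)}\Big)\ge40\min(\kappa,32\lambda)
\]
when $\kappa$ is small. The lemma follows from \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $\cM$ be as in Lemma~\ref{lem:Q}. On it $q\ge20b$ and $n\le2$, so $bn/q\le1/10$. By \eqref{eq:I}, the function $M=-I$ satisfies the equation of Lemma~\ref{lem:lyap} with a positive forcing term. So $M>0$, and hence $x\ne0$, on $\cM$. Also $a<3/2$ and $b<\kappa a\le a/4$. By case (ii) of that lemma, the continuous function $-s+G_b(M,q)$ increases strictly along every nonconstant orbit in $\cM$. It takes the same value at $p^+$ and $p^-$. Therefore $\cM\subset\{p^+,p^-\}$.

Taking $\cM=A^+$ gives $A^+=\{p^+\}$, and by symmetry $A^-=\{p^-\}$. The part of $\cA$ outside the basin of $\cK$ is compact and invariant, and it misses $O$ and $\cD^\pm$. Since $p^\pm\in\cD^\pm$, it must be empty. Thus at $\rho_*$ every orbit in $\R^3$ enters $B$, and every orbit in $B^\pm$ tends to $p^\pm$.

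Both properties persist for nearby parameters. For the first, a fixed compact absorbing set flows into $\operatorname{int}B$ in bounded time. For the second, $k<\lambda$ means that $\sigma<\beta+1$ in the original units, so the wing centers are linearly stable. The proof of part (1) now shows that for $\rho$ slightly larger than $\rho_*$ the Lorenz flow is itself a model flow. By Proposition~\ref{pro:unique} it is equivalent to $X_1$, and the equivalence carries the invariant trefoil of $X_1$ to a heteroclinic trefoil.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
The periodic orbits of $X_1$ realize all Lorenz links. Apart from the two corner orbits they correspond, as links, to the periodic orbits of the modular flow \cite{Ghy07,BP21}. Hence (1) implies (3) by Theorem~\ref{thm:main}(1) and the cone conditions established in its proof. Clearly (3) implies (2), and (2) implies (1) by Theorem~\ref{thm:below}. The last assertion follows from Theorem~\ref{thm:main}(2).
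\end{proof}

\begin{remark}\label{rem:open}
To extend Theorem~\ref{thm:main}(2) to all $3\sigma>2\beta+1$, it would suffice to show that at the single parameter $\rho_*$ the wing centers are linearly stable and every orbit converges to an equilibrium. Our argument proves this only when $k<\kappa\beta$. The results also say nothing about the strange attractor or about the T-points considered in \cite{BP21,Pin23}, since the chaotic set found here is of saddle type.
\end{remark}

\end{document}
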